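\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Li}{\mathcal L}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[The absolute quadric and distinct distances]{On the use of the absolute quadric for distinct distances in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that $N$ points on the sphere or in the hyperbolic plane determine $\Omega(N/\log N)$ distinct distances. The same argument covers the Euclidean plane. It does not invoke the Guth--Katz incidence theorem, ruled surfaces or the Szemer\'edi--Trotter theorem. Its only non-elementary input is the ham sandwich theorem.

The isometries taking a point $p$ to a point $q$ form a line in $\mathbb{RP}^3$. Over the complex numbers, the $N^2$ lines arising from $N$ points meet a fixed quadric in a Cartesian product. Hence a surface of degree $d$ contains at most $2dN$ of them, for every $d$. With this bound in hand, the incidence count is a brief induction.
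\end{abstract}

\maketitle

\section{Introduction}

The lower bound $\Omega(N/\log N)$ for the number of distinct distances among $N$ points of the Euclidean plane is due to Guth and Katz \cite{GK}. Their argument consists of a reduction and an incidence estimate. The reduction goes back to Elekes and Sharir \cite{ES}. For $p,q$ in the point set $S$, the rigid motions taking $p$ to $q$ form a line $l_{pq}$ in a three-dimensional space, and $l_{pq}$ meets $l_{p'q'}$ exactly when
\begin{equation}\label{quad}
\dist(p,p')=\dist(q,q'),\qquad (p,p',q,q')\in S^4.
\end{equation}
The incidence estimate is the following.

\begin{theorem}[Guth--Katz]\label{GKT}
Take at most $N^2$ lines in $\R^3$, with $O(N)$ of them through any point, in any plane, and in any regulus. Then $O(N^3\log N)$ pairs of these lines intersect.
\end{theorem}

This bounds the second moment $E(S)$, that is, the number of solutions of \eqref{quad}. If $\Delta(S)$ is the set of distances, zero included, then the Cauchy--Schwarz inequality gives
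\begin{equation}\label{cs}
N^4\le |\Delta(S)|\,E(S).
\end{equation}
Throughout, $|\cdot|$ applied to a finite set is its cardinality, and the constants in $O$ and $\Omega$ are absolute.

\medskip
Tao \cite{T} explained how to carry the reduction over to the sphere $\mathbb S^2$, and indicated that the hyperbolic plane $\mathbb H^2$ should behave in the same way. Rudnev and Selig \cite{RS} gave a proof in both cases. They wrote down the Pl\"ucker coordinates of $l_{pq}$, checked the three hypotheses of Theorem \ref{GKT} in turn, and applied that theorem.

Most of the work in these proofs lies inside Theorem \ref{GKT}. Points on two lines are handled there by the flecnode polynomial and the theory of ruled surfaces. Points on three or more lines need a separate argument, involving polynomial partitioning, the Szemer\'edi--Trotter theorem, and singular and flat lines. Guth \cite{G} found a shorter route using partitioning polynomials of bounded degree, but it yields only $N^{1-\varepsilon}$ distances. Pham, Shen, Tran and Xue \cite{PSTX} recently removed partitioning from the case of three or more lines, by a long algebraic argument which still draws on ruled surfaces.

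\medskip
The purpose of this note is to show that the distance problem does not need Theorem \ref{GKT}. The algebraic geometry in its proof serves to pass from planes and reguli to surfaces of high degree. For the lines $l_{pq}$ one can deal with all surfaces directly: one of degree $d$ contains at most $2dN$ of the lines. Guth \cite{G} proved a bound $C_dN$ in the Euclidean case, with $C_d$ depending on $d$. What matters here is that the dependence is linear, even for $d$ comparable to $N$.

The ratio of the number of lines in a variety to its degree was introduced as a measure of concentration by Walsh \cite{W}. It is also central to the work of Tidor, Yu and Zakharov \cite{TYZ} on distances in $\R^3$. Our contribution is the estimate of this ratio in Lemma \ref{grid}, which we have not found in the literature, and the short proof it makes possible.

\section{Main results}

We prove the following statement, which for $\mathbb S^2$ and $\mathbb H^2$ is \cite[Theorem 2]{RS}.

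\begin{theorem}\label{main}
Any $N\ge2$ points in $\mathbb S^2$, $\mathbb H^2$ or $\R^2$ determine $\Omega(N/\log N)$ distinct distances.
\end{theorem}

It comes with the usual second moment estimate.

\begin{theorem}\label{moment}
Any set $S$ of $N\ge2$ points in $\mathbb S^2$, $\mathbb H^2$ or $\R^2$ satisfies $E(S)=O(N^3\log N)$.
\end{theorem}

The further results of \cite{RS}, on indefinite forms and on directions, are not treated here.

\medskip
We close this section with the incidence bound that takes the place of Theorem \ref{GKT}. Let $I(P,\Li)$ denote the number of pairs $(x,l)\in P\times\Li$ with $x\in l$.

\begin{theorem}\label{inc}
There is an absolute constant $C$ with the following property. Let $\Li$ be a set of $L\le N^2$ lines in $\R^3$, such that
\begin{itemize}
\item[(i)] at most $N$ lines pass through any point,
\item[(ii)] for every $d$, the zero set of a nonzero real polynomial of degree $d$ contains at most $2dN$ lines.
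\end{itemize}
Then every set $P$ of $m$ points satisfies
$$I(P,\Li)\le m+C\sqrt{mLN}.$$
\end{theorem}

Apart from the coefficient of $m$, this is a special case of the much more general \cite[Theorem 1.2]{W}. We prove it directly, by partitioning and induction on the lines in the zero set, as in \cite{GK}, with only trivial estimates in the cells, as in \cite{KMS}. Keeping the coefficient of $m$ below $2$, a device found in \cite{SoT}, lets us treat points on two lines together with all the others.

\section{Mapping pairs of points to lines}\label{lines}

\subsection{Background}

Let $\kappa\in\{1,0,-1\}$ be the curvature. For $\kappa=1$, identify $\mathbb S^2$ with $\C\cup\{\infty\}$ by stereographic projection from a point outside $S$. For $\kappa=0$, identify $\R^2$ with $\C$. For $\kappa=-1$, use the Poincar\'e disc. In each case $S\subset\C$, and $1+\kappa|p|^2>0$ for all $p\in S$.

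The orientation-preserving isometries of these models are the maps
$$
g_{a,b}(z)=\frac{az+b}{\bar a-\kappa\bar bz},\qquad (a,b)\in\C^2,\quad |a|^2+\kappa|b|^2>0.
$$
Two pairs $(a,b)$ give the same map exactly when they are real multiples of each other. Regarding $\C^2$ as $\R^4$, we thus view the group as a subset of $\mathbb{RP}^3$.

For $p,q\in S$, let $l_{pq}$ be the set of elements of this group that take $p$ to $q$. The map $g_{1,-p}$ takes $p$ to $0$, the map $g_{1,q}$ takes $0$ to $q$, and the rotations about $0$ are the maps $g_{\lambda,0}$. So $l_{pq}$ consists of the compositions $g_{1,q}\,g_{\lambda,0}\,g_{1,-p}$. Multiplying the three matrices, we obtain
\begin{equation}\label{line}
l_{pq}:\qquad a=\lambda+\kappa\bar\lambda\,\bar pq,\qquad b=\bar\lambda q-\lambda p,\qquad \lambda\in\C\setminus\{0\},
\end{equation}
and taking determinants,
\begin{equation}\label{det}
|a|^2+\kappa|b|^2=|\lambda|^2(1+\kappa|p|^2)(1+\kappa|q|^2)>0.
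\end{equation}
The map $\lambda\mapsto(a,b)$ is real-linear, and injective by \eqref{det}. Hence $l_{pq}$ is a full line in $\mathbb{RP}^3$. Let $\Li=\{l_{pq}:p,q\in S\}$, a set of at most $N^2$ lines.

\subsection{Checking Conditions (i), (ii) of Theorem \ref{inc}}

\begin{lemma}\label{basic}
At most $N$ lines of $\Li$ pass through any point. Moreover, $E(S)$ is at most four times the number of ordered pairs of lines of $\Li$ that meet or coincide.
\end{lemma}

\begin{proof}
A point of a line of $\Li$ is an isometry $g$, and every line of $\Li$ through it has the form $l_{p,g(p)}$ with $p\in S$. This proves the first claim.

If \eqref{quad} holds, some orientation-preserving isometry takes $p$ to $q$ and $p'$ to $q'$, so $l_{pq}\cap l_{p'q'}\ne\emptyset$. It remains to see that each line comes from at most two pairs. Suppose that $l_{pq}=l_{p'q'}$, and take $g$ on this line. For every rotation $\rho$ about $p$ the isometry $g\rho$ is on it too, so $\rho$ fixes $p'$. Therefore $p'$ is either $p$ or, on the sphere, its antipode, and $q'=g(p')$.
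\end{proof}

The next lemma is the key step. It concerns the \emph{absolute} quadric $|a|^2+\kappa|b|^2=0$. The line $l_{pq}$ has no real points on this quadric, but it has two complex ones, and either of them displays $p$ and $q$ as separate coordinates. Labelling a line by two points in this way is classical line geometry, cf.\ \cite{PW}. It reduces the lemma to the Schwartz--Zippel bound for zeros in a grid.

\begin{lemma}\label{grid}
A nonzero homogeneous polynomial of degree $d$ on $\R^4$ vanishes identically on at most $2dN$ lines of $\Li$.
\end{lemma}

\begin{proof}
Let $T\subset S\times S$ be the set of pairs $(p,q)$ such that the polynomial vanishes on $l_{pq}$. Rewriting it in terms of $a,\bar a,b,\bar b$, we get a nonzero homogeneous $G\in\C[x,y,u,v]$ of degree $d$, such that
\begin{equation}\label{vanish}
G(a,\bar a,b,\bar b)=0\quad\text{on } l_{pq}\text{ for all }(p,q)\in T.
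\end{equation}
Put $Q=xy+\kappa uv$ if $\kappa\ne0$, and $Q=y$ if $\kappa=0$. By \eqref{det}, $Q(a,\bar a,b,\bar b)$ has no zeros on any line \eqref{line}. So we may cancel factors $Q$ from $G$ without affecting \eqref{vanish}, and assume that $Q$ does not divide $G$ and $\deg G\le d$. Then
$$H(u,v)=G(1,-\kappa uv,u,v)$$
is not the zero polynomial. Otherwise $y+\kappa uv$ would divide $G(1,y,u,v)$, and its homogenisation $Q$ would divide $G$. Note that $H$ has degree at most $d$ in each of its two variables.

For $(p,q)\in T$, substituting \eqref{line} into \eqref{vanish} gives
$$
G\big(\lambda+\kappa\bar\lambda\bar pq,\;\; \bar\lambda+\kappa\lambda p\bar q,\;\; \bar\lambda q-\lambda p,\;\; \lambda\bar q-\bar\lambda\bar p\big)=0\qquad\text{for all }\lambda\ne0.
$$
The left-hand side is a polynomial in $\lambda$ and $\bar\lambda$, so all its coefficients vanish. We may therefore replace $\lambda$ by $1$ and $\bar\lambda$ by $0$, which yields
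$$
H(-p,\bar q)=G(1,\kappa p\bar q,-p,\bar q)=0 .
$$
There are at most $d$ values of $p$ for which $H(-p,\cdot)$ is identically zero, and each belongs to at most $N$ pairs in $T$. Every other $p\in S$ belongs to at most $d$ pairs. Thus $|T|\le 2dN$.
\end{proof}

The cases $d=1,2$ dispose of planes and reguli, so a reader content to quote Theorem \ref{GKT} could stop here. The next section proves what is needed without it.

\section{Proof of Theorems \ref{main}--\ref{inc}}

We use the polynomial partitioning lemma \cite[Theorem 4.1]{GK}. Its short derivation from the ham sandwich theorem is recalled in the Appendix.

\begin{lemma}\label{part}
There is an absolute constant $C_0\ge1$ with the following property. For any $m$ points in $\R^3$ and any real $D>0$, there is a nonzero real polynomial of degree at most $D$, with zero set $Z$, such that each connected component of $\R^3\setminus Z$ contains at most $C_0m/(1+D)^3$ of the points.
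\end{lemma}

We also use two trivial bounds, valid for any $m$ points and $L$ lines:
\begin{equation}\label{triv}
I\le m+L\sqrt m,\qquad\qquad I\le L+m^2.
\end{equation}
For the first, let $r(x)$ be the number of lines through $x$. Two lines share at most one point, so $\sum_x r(x)(r(x)-1)\le L^2$. Now apply the Cauchy--Schwarz inequality to $\sum_{r(x)\ge1}(r(x)-1)$. For the second, a line with $s$ points contributes $s\le 1+s(s-1)$ incidences, and two points lie on only one line.

\subsection{Proof of Theorem \ref{inc}}

Set $C=1030\,C_0$, fix $N$, and argue by induction on $L$, the case $L=0$ being trivial. Both conditions pass to subsets of $\Li$. If some line misses $P$, delete it and apply the induction hypothesis. Otherwise $L\le mN$, by (i). Put
$$
X=\sqrt{mLN}\ge L,\qquad\qquad D=\frac18\min\left(\frac LN,\,\frac XL\right),
$$
and let $Z$ be given by Lemma \ref{part} for $P$ and $D$.

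\medskip
\emph{Points on $Z$.} By (ii), at most $2DN\le L/4$ lines lie in $Z$. By induction, these have at most $|P\cap Z|+CX/2$ incidences with $P\cap Z$. Every other line meets $Z$ in at most $D$ points, and $DL\le X$. Hence
\begin{equation}\label{on}
I(P\cap Z,\Li)\le|P\cap Z|+\tfrac12CX+X.
\end{equation}

\emph{Points off $Z$.} Suppose that the $i$th component of $\R^3\setminus Z$ contains $m_i$ points of $P$ and is met by $L_i$ lines. A line meets at most $1+D$ components, so
$$
m_i\le\frac{C_0m}{(1+D)^3},\qquad\qquad \sum_iL_i\le(1+D)L\le2X.
$$
If $D=L/(8N)$, apply the first bound \eqref{triv} in each component:
$$
I(P\setminus Z,\Li)\le\sum_i\big(m_i+L_i\sqrt{m_i}\big)\le|P\setminus Z|+L\sqrt{\frac{C_0m}{D}}=|P\setminus Z|+\sqrt{8C_0}\,X.
$$
If $D=X/(8L)$, apply the second one:
$$
I(P\setminus Z,\Li)\le\sum_i\big(L_i+m_i^2\big)\le2X+\frac{C_0m^2}{D^3}=2X+512\,C_0\frac{L}{N^2}X.
$$
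Since $L\le N^2$, in both cases $I(P\setminus Z,\Li)\le|P\setminus Z|+514\,C_0X$. Adding \eqref{on}, we get
$$I(P,\Li)\le m+\big(\tfrac12C+515\,C_0\big)X=m+CX,$$
which closes the induction. \qed

\subsection{Conclusion of proofs of Theorems \ref{main}, \ref{moment}}

Let $\Li$ be the set of lines from Section \ref{lines}. Choose a plane in $\mathbb{RP}^3$ that contains none of these lines and none of their finitely many intersection points, and identify its complement with $\R^3$. Condition (i) of Theorem \ref{inc} holds by Lemma \ref{basic}. Condition (ii) follows from Lemma \ref{grid}, upon homogenising the polynomial.

For $k\ge2$, let $m_k$ be the number of points lying on at least $k$ lines. Theorem \ref{inc} gives $km_k\le m_k+C\sqrt{m_kN^3}$, that is,
$$
m_k\le\frac{C^2N^3}{(k-1)^2}.
$$
A point on exactly $r$ lines accounts for $r(r-1)=\sum_{k=2}^r2(k-1)$ ordered pairs of distinct lines, and $r\le N$. So, by Lemma \ref{basic},
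$$
E(S)\le4N^2+8\sum_{k=2}^N(k-1)m_k\le4N^2+8C^2N^3\sum_{k=2}^N\frac1{k-1}=O(N^3\log N).
$$
This is Theorem \ref{moment}, and Theorem \ref{main} follows by \eqref{cs}. \qed

\section*{Appendix. Derivation of Lemma \ref{part} via the ham sandwich theorem}

The argument is that of \cite[Section 4]{GK}. Say that a polynomial \emph{bisects} a finite set if it is positive on at most half of the set and negative on at most half. The polynomial ham sandwich theorem of Stone and Tukey \cite{StT}, in its form for finite sets \cite[Section 4]{GK}, states that any $t$ finite subsets of $\R^3$ are simultaneously bisected by a nonzero polynomial of degree at most $ct^{1/3}$. Here $c\ge1$ is absolute.

Let $J\ge0$ be the largest integer with $4c(2^{J/3}-1)\le D$. Choose $f_1,\dots,f_J$ in turn, so that $f_j$ bisects each of the $2^{j-1}$ sets of given points on which $f_1,\dots,f_{j-1}$ have prescribed nonzero signs. The product $f_1\cdots f_J$, taken to be $1$ if $J=0$, has degree at most
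$$c\sum_{j=1}^J2^{(j-1)/3}\le4c(2^{J/3}-1)\le D.$$
All the signs are constant on a component of the complement of its zero set, so each component contains at most $2^{-J}m$ points. By the maximality of $J$ we have $1+D\le4c\,2^{(J+1)/3}$. The lemma follows, with $C_0=128c^3$. \qed

\end{document}
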